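\documentclass[a4paper]{amsart}
\usepackage{a4wide}
\usepackage{amssymb,amsmath,amsthm,amsfonts}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Q}{\mathcal Q}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\Exc}{\mathrm{Exc}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\inter}{\mathrm{int}\,}
\newcommand{\ov}{\overline}

\title[Partial regularity for crystalline perimeters]{Partial regularity for minimizers of crystalline perimeters holds in dimension three and fails in dimension four}
\author{Claude}
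\date{Autonomous unpublished manuscript}
\keywords{Crystalline perimeter, minimal surfaces, partial regularity, singular set}
\subjclass[2020]{49Q05; 49Q20; 49N60}

\begin{document}

\begin{abstract}
We study minimizers of an anisotropic perimeter whose Wulff shape is a centrally symmetric polytope. In $\R^3$ we prove that, outside a closed set of dimension at most one, every minimizer is locally a bi-Lipschitz image of a half-space, and we characterize the polytopes for which one obtains Lipschitz graphs. In every higher dimension partial regularity is false: for the cube there are arbitrarily flat minimizers whose boundary fails to be a topological manifold on a set of nearly full measure.
\end{abstract}

\maketitle

\section{Introduction}
The surface tension of a faceted crystal is neither smooth nor strictly convex, so the regularity theory for minimal surfaces does not apply to it. This paper asks whether partial regularity survives the loss of ellipticity. Let $W\subset\R^n$, the Wulff shape, be a convex polytope with nonempty interior and $W=-W$. The associated crystalline norm and perimeter are
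\[
 \Phi(\nu)=\max_{\xi\in W}\xi\cdot\nu,\qquad P_\Phi(E,U)=\int_{\partial^*E\cap U}\Phi(\nu_E)\,d\Hh^{n-1}.
\]
A set $E$ of locally finite perimeter is a \emph{minimizer} in an open set $\Omega$ if
\begin{equation}\label{def:min}
 P_\Phi(E,U)\le P_\Phi(F,U)\qquad\text{whenever }E\Delta F\Subset U\Subset\Omega .
\end{equation}
We identify $E$ with its set of points of density one. Our main result concerns the physical dimension and holds for every such $W$.

\begin{theorem}\label{theo:main}
Let $n=3$ and let $E$ be a minimizer in $\Omega$. There is a relatively closed set $\Sigma(E)\subset\partial E\cap\Omega$, of Hausdorff dimension at most $1$, such that near every other point of $\partial E\cap \Omega$ the set $E$ coincides with the image of a half-space under a bi-Lipschitz homeomorphism of $\R^3$. Moreover, $\partial E$ is a Lipschitz graph near every point of a dense open subset of $\partial E\cap\Omega$.
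\end{theorem}

\begin{remark}
The dimension bound is optimal, since $\{x_1x_2>0\}$ is a minimizer when $W=[-1,1]^3$. For no polytope can one expect more than Lipschitz regularity, since any set whose normals lie in a cone on which $\Phi$ is linear is a minimizer.
\end{remark}

Whether the bi-Lipschitz charts can be replaced by graphs depends on $W$. Call an edge $[\xi_-,\xi_+]$ of $W$ \emph{long} if no parallel chord of $W$ is longer, that is, if $\frac12(\xi_+-\xi_-)\in\partial W$. Prisms and the regular octahedron have long edges. The truncated octahedron, the cuboctahedron and the regular dodecahedron and icosahedron have none.

\begin{theorem}\label{theo:graph}
Let $n=3$.
\begin{itemize}
\item[(i)] If $W$ has no long edge, then the boundary of every minimizer $E$ is a Lipschitz graph near each of its points outside $\Sigma(E)$.
\item[(ii)] If $W$ has a long edge, then there is a minimizer $E$ in $\R^3$ such that the points of $\partial E$ near which $\partial E$ is not a Lipschitz graph, in any direction, form a set of positive $\Hh^2$ measure.
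\end{itemize}
\end{theorem}

The restriction to $n=3$ in Theorem \ref{theo:main} is necessary.

\begin{theorem}\label{theo:four}
Let $n\ge4$, $W=[-1,1]^n$ and $\eps\in(0,1)$. There is a minimizer $E$ in $\R^n$ with $\{x_n<0\}\subset E\subset\{x_n<\eps\}$ such that the points of $\partial E\cap((0,1)^{n-1}\times\R)$ near which $\partial E$ is a topological manifold form a set of $\Hh^{n-1}$ measure at most $\eps$. If $n\ge5$, equality holds in \eqref{def:Qcube} below only when $|E\Delta F|=0$:
\begin{equation}\label{def:Qcube}
P_\Phi(E,B_R)\le P_\Phi(F,B_R)\qquad\text{for }E\Delta F\Subset B_R .
\end{equation}
\end{theorem}

When $\Phi$ is smooth and uniformly elliptic, minimizers are smooth outside an $\Hh^{n-3}$-negligible set, by the theorem of Schoen, Simon and Almgren \cite{SSA}. See \cite{Alm,Bom,Maggi} for almost minimizers. Building on Ambrosio and Paolini \cite{AP}, Goldman, Novaga and Ruffini \cite{GNR} showed that Reifenberg flatness outside such a set persists when \eqref{def:min} holds in balls of radius $r$ only up to an error $\Lambda r^{n-1}$, with $\Lambda$ small. They thus weaken minimality and keep ellipticity, while here we do the opposite.

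Crystalline minimal surfaces were studied by Taylor \cite{Tay78,Tay91} and by Taylor and Cahn \cite{TC}, mainly among polyhedral surfaces. A general minimizer is a quasiminimizer of the Euclidean perimeter, so it is uniformly rectifiable \cite{DS}, but this gives no control on its local topology. The work closest to ours is that of Ambrosio, Novaga and Paolini \cite{ANP}. They prove that in the plane, for any norm, almost minimizers are bounded by bi-Lipschitz curves outside an $\Hh^1$-negligible set. Novaga and Paolini \cite{NP} applied the planar theory to the level sets of minimizers of one-homogeneous functionals of two variables. To our knowledge, the validity of partial regularity for crystalline perimeters was open in every dimension $n\ge3$.

\subsubsection*{Comments on the proof}
Excess improvement by tilting is false in this setting. Instead we measure the excess with respect to the cones on which $\Phi$ is linear. A mollification argument shows that this excess tends to zero outside a set of dimension $n-2$ (Proposition \ref{prop:decay}). By Theorem \ref{theo:four}, this alone does not give regularity.

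In $\R^3$ we then distinguish vertices, edges and facets of $W$. At a vertex it is enough to cut the set with a cone (Lemma \ref{lem:cut}). The main step is the regularity criterion at an edge, Proposition \ref{prop:edge}. The usual cut-and-paste estimates would only show that a defect running along an edge shrinks exponentially. To show that it is absent we use variations whose gain does not depend on the size of the defect (Lemmas \ref{lem:shadow} and \ref{lem:entry}). At a facet the level curves of the surface converge to planar minimizers. As in \cite{NP} we exploit the fact that they are nested, and this reduces the problem to the previous two cases. Theorem \ref{theo:main} then follows from Federer's blow-up argument.

We do not treat non-symmetric polytopes, volume constraints or bounded mean curvature. For almost minimality in the sense of \cite{ANP,GNR}, on the other hand, Theorem \ref{theo:main} is false however small the error is.

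\begin{proposition}\label{prop:almost}
Let $W=[-1,1]^3$ and let $\omega:(0,\infty)\to(0,\infty)$ be nondecreasing. There is $E\subset\R^3$ such that
\[
P_\Phi(E,B_r(x))\le P_\Phi(F,B_r(x))+\omega(r)r^2\qquad\text{whenever }E\Delta F\Subset B_r(x),
\]
and such that the points near which $\partial E$ is not a topological manifold have positive $\Hh^2$ measure.
\end{proposition}

\section{Definitions and notation}
Our references for sets of finite perimeter are \cite{AFP,Maggi}. We write $a\les b$ if $a\le Cb$ with $C$ depending only on $W$, and $a^\pm=\max(\pm a,0)$. The exterior $E^e$ of $E$ is its set of points of density zero. The following standard facts about minimizers use only that $\Phi$ is convex and comparable to the Euclidean norm. See \cite[Chapters 16 and 21]{Maggi}, \cite[Section 3]{GNR} and, for slicing, \cite[Section 3.11]{AFP}.

\begin{itemize}
\item[(F1)] If $x\in\partial E$ and $B_r(x)\Subset\Omega$, then $|E\cap B_r(x)|\ges r^n$, $|B_r(x)\setminus E|\ges r^n$, and $P(E,B_r(x))$ is comparable to $r^{n-1}$. Hence, inside $\Omega$, the sets $E$ and $E^e$ are open and have the same boundary, and $\Hh^{n-1}(\partial E\setminus\partial^*E)=0$.
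\item[(F2)] Any sequence of minimizers has a subsequence $E_k$ converging in $L^1_{\rm loc}$ to a minimizer $F$. The measures $P_\Phi(E_k,\cdot)$ converge weakly to $P_\Phi(F,\cdot)$. For large $k$, a given compact subset of $F$ lies in $E_k$ and a given compact subset of $F^e$ lies in $E_k^e$.
\item[(F3)] Almost every line of direction $e_i$ meets $\partial E$ in a locally finite set. At each of these points it passes either from $E$ to $E^e$ or from $E^e$ to $E$. Points of the second kind are called \emph{entry points}. For Borel $g\ge0$, the integral $\int_{\partial^*E}g\,\nu_i^-$ is the integral over these lines of the sum of $g$ over the entry points.
\end{itemize}

For $\xi\in W$ we set
\[
\Phi_\xi(\nu)=\Phi(\nu)-\xi\cdot\nu\ge0,\qquad N(\xi)=\{\Phi_\xi=0\},\qquad C(\xi)=\{\lambda(w-\xi):w\in W,\ \lambda\ge0\},
\]
and $P_\xi(E,U)=\int_{\partial^*E\cap U}\Phi_\xi(\nu_E)\,d\Hh^{n-1}$. By the divergence theorem, $P_\Phi$ may be replaced by $P_\xi$ in \eqref{def:min} and in (F2).

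\begin{definition}
A set $E$ is \emph{calibrated by $\xi$} in $U$ if $P_\xi(E,U)=0$.
\end{definition}

Such a set is a minimizer in $U$, and $D_w1_E\ge0$ there for all $w\in C(\xi)$. Thus a Lipschitz curve in $U$ with velocity in $C(\xi)$ cannot leave $E$, and one with velocity in $-C(\xi)$ cannot leave $E^e$. Since $C(\xi)$ contains a neighborhood of $-\xi$, the set $E$ is locally a Lipschitz subgraph.

If $E$ is a minimizer, so are $-E^e$ and $E^e$, the latter because $W=-W$. Moreover, $E$ is calibrated by $\xi$ if and only if $E^e$ is calibrated by $-\xi$. All these notions are preserved when the same invertible linear map is applied to $E$, $W$ and $\xi$. We will also use (F1) and calibrations for a planar polygon which contains $0$ in its interior but need not be symmetric.

\begin{definition}\label{def:reg}
Let $n=3$. A point of $\partial E\cap\Omega$ is \emph{regular} if it has a neighborhood in which
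\begin{itemize}
\item[(R1)] $E$ coincides with the image of a half-space under a bi-Lipschitz homeomorphism of $\R^3$;
\item[(R2)] $\nu_E\in N(\xi_-)\cup N(\xi_+)$ almost everywhere, for some edge $[\xi_-,\xi_+]$ of $W$;
\item[(R3)] the points near which $E$ is calibrated by a vertex are dense in $\partial E$.
\end{itemize}
The remaining points form the relatively closed set $\Sigma(E)$.
\end{definition}

A point near which $E$ is calibrated by a vertex is regular.

\begin{definition}
A set $G$ is \emph{inward minimizing} if it satisfies \eqref{def:min} for all competitors $F\subset G$.
\end{definition}

Since $P_\Phi(F\cup G,U)+P_\Phi(F\cap G,U)\le P_\Phi(F,U)+P_\Phi(G,U)$, this is equivalent to
\begin{equation}\label{eq:inward}
P_\Phi(F\cup G,U)\le P_\Phi(F,U)\qquad\text{whenever }(G\setminus F)\cap U\Subset U\Subset\Omega .
\end{equation}
By iteration and lower semicontinuity, \eqref{eq:inward} passes to countable unions.

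Limits of closed sets are taken in the sense of Kuratowski. We recall that in a separable metric space every sequence of subsets has a subsequence converging in this sense.

\section{Calibrations and excess decay}
The two results of this section hold in every dimension.

\begin{lemma}[Cutting]\label{lem:cut}
Let $E$ be a minimizer in $\Omega$, let $\xi\in W$, and let $K=\bigcap_{i=1}^m\{x\cdot\nu_i>t_i\}$ with $0\ne\nu_i\in N(\xi)$. If $U\Subset\Omega$ is open and $E\cap K\cap U\Subset U$, then $E$ is calibrated by $\xi$ in $K\cap U$.
\end{lemma}

\begin{proof}
Let $F=E\setminus(K\cap U)$. Almost everywhere on $\partial^*F\cap\partial K\cap U$ the normal of $F$ is the outer normal of $\R^n\setminus K$, which lies in $N(\xi)$. Hence $P_\xi(E,U)\le P_\xi(F,U)=P_\xi(E,U\setminus\ov K)$.
\end{proof}

For a vertex $\xi$, the lemma applies to $K=y-\inter C(\xi)$. Applied to $E^e$ and $-\xi$, it gives the same conclusion for $K=y+\inter C(\xi)$ when $E^e\cap K\cap U\Subset U$.

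We define the excess by
\[
\Exc(E,x,r)=\min_{\xi\text{ vertex of }W}\frac{P_\xi(E,B_r(x))}{r^{n-1}} .
\]

\begin{proposition}[Excess decay]\label{prop:decay}
If $E$ is a minimizer in $\Omega$, then $\Exc(E,x,r)\to0$ as $r\to0$ for all $x\in\Omega$ outside a set of Hausdorff dimension at most $n-2$.
\end{proposition}

\begin{proof}
Fix $\chi\in C_c^\infty(\Omega;[0,1])$. In this proof constants may depend on $\chi$. Let $\varrho_r$ be a radial mollifier supported in $B_{3r}$ with $\varrho_r\ges r^{-n}$ on $B_{2r}$. Put $\mu=P_\Phi(E,\cdot)$ and $w=1_E*\varrho_r$. Given $x$, choose a vertex $\xi$ with $\Phi(-\nabla w(x))=-\xi\cdot\nabla w(x)$. Then
\[
\mu*\varrho_r(x)-\Phi(-\nabla w(x))=\int_{\partial^*E}\varrho_r(x-y)\,\Phi_\xi(\nu_E(y))\,d\Hh^{n-1}(y)\ges\frac1r\,\Exc(E,x,2r).
\]
The superlevel sets of $\chi w+(1-\chi)1_E$ are competitors for $E$, so the coarea formula gives
\[
\int\chi\,d\mu\le\int\chi\,\Phi(-\nabla w)+C\int|\nabla\chi|\,|w-1_E|\le\int\chi\,\Phi(-\nabla w)+Cr .
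\]
Since also $\int\chi\,(\mu*\varrho_r)\le\int\chi\,d\mu+Cr$, we obtain
\[
\int\chi(x)\,\Exc(E,x,2r)\,dx\le Cr^2 .
\]
Let $\gamma>0$. If $\Exc(E,x,r)>r^\gamma$, then $\Exc(E,\cdot,2r)\ges r^\gamma$ on $B_r(x)$. The points $x$ of a given compact set with this property can therefore be covered by $Cr^{2-n-\gamma}$ balls of radius $2r$. Those which have it for infinitely many $r=2^{-k}$ form a set of dimension at most $n-2+\gamma$, and at all other points the excess tends to zero. As $\gamma$ is arbitrary, the claim follows.
\end{proof}

\section{Density estimates for shadows}
From now on $n=3$, except in the proof of Theorem \ref{theo:four}. We write $D=(-1,1)^2$ and $\Q=[-1,1]^3$.

Suppose that $W\cap\{x_3=1\}=W'\times\{1\}$ is a facet of $W$. For $\xi=(\xi',1)$ in this facet let
\[
\phi_\xi(p)=\max_{w\in W'}(w-\xi')\cdot p\ge0\qquad(p\in\R^2).
\]
If $\xi'$ is interior to $W'$, then $\phi_\xi(p)\ges|p|$. Because $W$ is a polytope, there is $c>0$ such that
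\begin{equation}\label{eq:facet}
\Phi_\xi(p,1)\ge\phi_\xi(p),\qquad\text{with equality if }|p|\le2c .
\end{equation}
The next lemma controls the shadow of the part of a set lying above a given level, no matter how thin that part is.

\begin{lemma}\label{lem:shadow}
Let $G$ be open and inward minimizing in $\inter\Q$, and assume that there $\{x_3<-\eps\}\subset G\subset\{x_3<\eps\}$, with $\eps<1/8$. For $p\in D$ and $t\in\R$ put
\[
u(p)=\max\{x_3:(p,x_3)\in\ov G\},\qquad S=\{u\ge t\}.
\]
Then $S$ has locally finite perimeter in $\frac34D$, and for all $\xi$ in the facet and all Lipschitz $\chi\ge0$ compactly supported in $\frac34D$,
\begin{align}
\int_{\partial^*S}\chi\,d\Hh^1&\les\int_S|\nabla\chi|,\label{eq:sh1}\\
\int_{\partial^*S}\chi\,\phi_\xi(\nu_S)\,d\Hh^1&\le\int_S\phi_\xi(\nabla\chi)+C\eps\|\nabla\chi\|_\infty .\label{eq:sh2}
\end{align}
Moreover,
\begin{equation}\label{eq:sh3}
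|S\cap B_r(p)|\ges r^2\qquad\text{if }p\in S\text{ and }B_r(p)\subset\tfrac34D .
\end{equation}
\end{lemma}

\begin{proof}
The function $u$ is upper semicontinuous, so the Lipschitz functions $u_N(p)=\sup_q(u(q)-N|p-q|)$ decrease to $u$ as $N\to\infty$. Let $N\ge2$. In $\frac78D\times(-\frac12,\frac12)$ the subgraph of $u_N$ is the union of the translates $G+w$ over rational $w=(w',w_3)$ with $-2\eps<w_3<-N|w'|$. It is therefore inward minimizing there. Its energy is $\int f(-\nabla u_N)$, where $f(p)=\Phi_\xi(p,1)$.

Let $\beta:\R\to[0,1]$ be smooth and nondecreasing, and let $\chi\ge0$ be Lipschitz with compact support in $\frac78D$. For small $\sigma>0$ we compare $u_N$ with $u_N-\sigma\chi\beta(u_N)$. Minus the gradient of this function is
\[
(1-\sigma\chi\beta'(u_N))(-\nabla u_N)+\sigma\beta(u_N)\nabla\chi .
\]
The function $f$ is convex and Lipschitz, and $f(0)=0$. Together with \eqref{eq:facet} this gives, for $\theta\in[0,1]$ and $|q|\le c$,
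\[
f(\theta p+q)\le\theta f(p)+\phi_\xi(q)+C|q|\,1_{\{|p|>c\}} .
\]
Dividing the resulting inequality by $\sigma$ and using $f\ge\phi_\xi$, we find
\begin{equation}\label{eq:sh4}
\int\chi\,\phi_\xi\bigl(-\nabla[\beta(u_N)]\bigr)\le\int\beta(u_N)\Bigl(\phi_\xi(\nabla\chi)+C|\nabla\chi|\,1_{\{|\nabla u_N|>c\}}\Bigr).
\end{equation}
First take $\xi$ interior to the facet, $\chi=1$ on $\frac34D$, and $\beta'=1/(4\eps)$ on $[-\eps,\eps]$. This yields $\int_{\frac34D}|\nabla u_N|\les\eps$, and hence $|\{|\nabla u_N|>c\}\cap\frac34D|\les\eps$. Next let $\beta$ decrease to $1_{[t,\infty)}$ in \eqref{eq:sh4}, and then let $N\to\infty$. Since $\{u_N\ge t\}$ decreases to $S$, lower semicontinuity gives \eqref{eq:sh1}, by taking $\xi$ interior, and \eqref{eq:sh2}.

Finally let $p\in S$, $s<t$ and $m(r)=|\{u\ge s\}\cap B_r(p)|$. Since $G$ is open, $m(r)>0$ for all $r>0$. By \eqref{eq:sh1} at level $s$ and the isoperimetric inequality, $m^{1/2}\les m'$ almost everywhere. Thus $m(r)\ges r^2$, and letting $s\uparrow t$ proves \eqref{eq:sh3}.
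\end{proof}

\section{Edges and facets}

\subsection{Regularity along an edge}
Fix an edge $[\xi_-,\xi_+]$ of $W$, with midpoint $\xi$. We call linear coordinates \emph{adapted} to this edge if the two adjacent facets lie in $\{x_1=1\}$ and $\{x_2=1\}$, and
\[
\xi_\pm=(1,1,\pm1),\qquad\xi=(1,1,0).
\]
Such coordinates exist for either ordering of the two facets. Near $\xi$ the polytope coincides with $\{x_1\le1,\ x_2\le1\}$, and $W=-W$. Hence, for $i=1,2$,
\begin{equation}\label{eq:edge}
\Phi_\xi(e_i)=0,\qquad\Phi_\xi(-e_i)=2,\qquad\Phi_\xi(\nu)\ges\nu_i^- .
\end{equation}
The cone $N(\xi_\pm)$ contains $e_1$, $e_2$ and $(m,m,\pm1)$, for some large $m$ depending only on $W$.

\begin{proposition}\label{prop:edge}
There is $\delta>0$, depending only on $W$, with the following property. In adapted coordinates, let $E$ be a minimizer in a neighborhood of $\Q$ with $0\in\partial E$. Assume that for some $\rho\in(0,\delta/3]$,
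\begin{gather}
\ov E\cap\Q\cap\{x_1\ge-3\rho,\ x_2\ge0\}\subset\{x_1<\delta,\ x_2<\delta\},\label{h1}\\
\ov{E^e}\cap\Q\cap\{x_1\le0,\ x_2\le0\}\subset\{x_1>-\rho,\ x_2>-\rho\},\label{h2}\\
P_\xi\bigl(E,[-3\rho,0]\times[-\delta,\delta]\times[-1,1]\bigr)<7\rho\delta .\label{h3}
\end{gather}
Then $0$ is a regular point.
\end{proposition}

We keep these assumptions throughout the subsection. By compactness there is $\tau\in(0,\rho)$, depending on $E$, such that \eqref{h1} still holds with $x_2\ge-\tau$ on the left, and \eqref{h2} still holds with $x_1,x_2\le\tau$ on the left. We use \eqref{h1} and \eqref{h2} in this form, and we put $O=(-\tau,\tau)^2$. We also fix $\chi_3\in C_c^\infty((-\frac34,\frac34);[0,1])$ equal to $1$ on $[-\frac12,\frac12]$.

The first lemma gives a bound on almost every single plane $\{x_2=t\}$, and not only on average. It is here that the symmetry of $W$ is essential.

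\begin{lemma}\label{lem:entry}
For almost every $t\in(-\tau,\tau)$, the set of $z\in(-\frac12,\frac12)$ for which the line $x_1\mapsto(x_1,t,z)$ has an entry point with $-\rho\le x_1<1$ has measure $\les\delta$.
\end{lemma}

\begin{proof}
Let $\zeta$ be an interior point of the facet $W\cap\{x_2=-1\}$. Put $w=\frac12(\xi-\zeta)$, so that $w_2=1$. Since $\Phi_\zeta(\nu)\ges|\nu_1|$, \eqref{eq:edge} gives
\begin{equation}\label{eq:gain}
\Phi_\xi(\nu)-2(w\cdot\nu)^-=\min(\Phi_\xi(\nu),\Phi_\zeta(\nu))\ges\nu_1^- .
\end{equation}
Let $\chi_1$ be smooth, equal to $0$ on $(-\infty,-3\rho]$ and to $1$ on $[-\rho,\infty)$, with $0\le\chi_1'\le1/\rho$. Let $\beta$ increase smoothly from $0$ to $1$, with $\beta'$ supported in $(-\tau,\tau)$. Set
\[
\chi=\chi_1(x_1)\chi_3(x_3),\qquad\theta=\chi\,\beta(x_2).
\]
By \eqref{h1}, the part of $\partial E\cap\Q$ in the support of $\theta$ lies in $[-\delta,\delta]^2\times[-\frac34,\frac34]$. By (F1) it has area $\les\delta$. We may thus cut $\theta$ off, without changing it near $\partial E\cap\Q$, so that it has compact support in $\inter\Q$.

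For small $\sigma>0$ the map $x\mapsto x-\sigma\theta(x)w$ is a diffeomorphism. The cofactor matrix of its differential sends $\nu$ to
\[
(1-\sigma\,w\cdot\nabla\theta)\,\nu+\sigma(w\cdot\nu)\nabla\theta,\qquad\text{where }\nabla\theta=\chi\beta'e_2+\beta\,\partial_1\chi\,e_1+\beta\,\partial_3\chi\,e_3 .
\]
We compare $E$ with its image, using the area formula, the subadditivity of $\Phi_\xi$, \eqref{eq:edge} and $\partial_1\chi\ge0$. With all integrals taken over $\partial^*E\cap\Q$, this gives
\[
\int\chi\beta'\bigl(\Phi_\xi(\nu)-2(w\cdot\nu)^-\bigr)\le\int\beta\Bigl(|w\cdot\nabla\chi|\,\Phi_\xi(\nu)+2(w\cdot\nu)^-\partial_1\chi+C|\partial_3\chi|\Bigr).
\]
By \eqref{eq:gain} we have $2(w\cdot\nu)^-\le\Phi_\xi(\nu)$. The terms containing $\partial_1\chi$ are therefore $\les\delta$ by \eqref{h3}. Those containing $\partial_3\chi$ are $\les\delta$ by the area bound. Using \eqref{eq:gain} on the left-hand side, we get
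\[
\int\chi\,\beta'(x_2)\,\nu_1^-\les\delta .
\]
Since $\beta'$ is an arbitrary smooth probability density supported in $(-\tau,\tau)$, the claim follows from (F3).
\end{proof}

For $y\in O$ we introduce the open quadrants
\[
Q^+(y)=\{p\in D:p_1>y_1,\ p_2>y_2\},\qquad Q^-(y)=\{p\in D:p_1<y_1,\ p_2<y_2\},
\]
and we let $J_+=(\frac14,\frac12)$ and $J_-=-J_+$.

\begin{lemma}\label{lem:close}
If $\delta$ is small enough, then for almost every $y\in O$ each of the intervals $J_\pm$ contains a point $z$ such that
\begin{equation}\label{eq:close}
Q^+(y)\times\{z\}\subset E^e\qquad\text{or}\qquad Q^-(y)\times\{z\}\subset E .
\end{equation}
\end{lemma}

\begin{proof}
Fix $y\in O$ such that Lemma \ref{lem:entry} holds for $t=y_2$, and such that the line $x_1\mapsto(x_1,y_2,z)$ is as in (F3) for almost every $z$. Let
\[
K=\{x_1<y_1\}\cup\{x_1<\delta,\ x_2<y_2\},\qquad V=\inter\Q\cap\{x_1<\delta\},\qquad G=K\cup(E\cap V).
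\]
We claim that $G$ is inward minimizing in $\inter\Q$. Let $F\subset G$ with $G\setminus F\Subset\inter\Q$. The set $K$ is calibrated by $\xi$, so replacing $F$ by $F\cup K$ does not increase the energy. By \eqref{h1} we have $(E\cap V)\setminus(F\cup K)\Subset V$. Hence \eqref{eq:inward} for $E$ in $V$ shows that replacing $F\cup K$ by $G$ does not increase it either.

We apply Lemma \ref{lem:shadow} to $G$ and to the facet $W\cap\{x_1=1\}$, with $x_1$ as the vertical variable, $\eps=\delta$, and level $y_1+\sigma$ for a small $\sigma>0$. The shadow $S$ is a closed set in the $(x_2,x_3)$-square, and
\[
\{x_2\le y_2\}\subset S\subset\{x_2<\delta\}.
\]
Take $\chi=\chi_2(x_2)\chi_3(x_3)$, where $\chi_2$ rises linearly from $0$ to $1$ on $[-2\sqrt\delta,-\sqrt\delta]$, equals $1$ on $[-\sqrt\delta,\frac12]$, and falls linearly to $0$ on $[\frac12,\frac58]$. On $S$ we have $\partial_2\chi\ge0$. Since $\phi_\xi(e_2)=0$, it follows that $\phi_\xi(\nabla\chi)\les|\partial_3\chi|$ there. Moreover $\phi_\xi(\nu)\ges\nu_2^-$. Therefore \eqref{eq:sh2} gives
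\[
\int_{\partial^*S}\chi\,\nu_2^-\,d\Hh^1\les\sqrt\delta .
\]
By slicing, for all $z\in(-\frac12,\frac12)$ outside a set of measure $\les\sqrt\delta$, the function $1_S(\cdot,z)$ agrees almost everywhere with a nonincreasing function.

Take such a $z$, and suppose that $E$ meets $Q^+(y)\times\{z\}$ at a point with $x_1>y_1+\sigma$. Since $E$ is open, the slice of $S$ at $z$ contains an interval lying above $y_2$. Being closed, it then contains $[y_2,a]$ for some $a>y_2$. The points of $S$ with $x_2>y_2$ are shadows of points of $\ov E$. By compactness, $\ov E$ contains a point $(b,y_2,z)$ with $y_1<b<\delta$.

The only property of $E$ used so far, besides minimality, is that $\ov E\cap\Q\cap\{x_1\ge y_1,\ x_2\ge y_2\}$ lies in $\{x_1<\delta,\ x_2<\delta\}$. By \eqref{h2}, the same argument applies to $-E^e$ and $-y$. After discarding another set of $z$ of measure $\les\sqrt\delta$, we find that if $E^e$ meets $Q^-(y)\times\{z\}$ at a point with $x_1<y_1-\sigma$, then $\ov{E^e}$ contains a point $(b',y_2,z)$ with $-\rho<b'<y_1$.

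If both events occur and the line is as in (F3), then it has an entry point in $[b',b]$. We now use Lemma \ref{lem:entry} and let $\sigma\to0$. The set of $z\in(-\frac12,\frac12)$ such that $E$ meets $Q^+(y)\times\{z\}$ and $E^e$ meets $Q^-(y)\times\{z\}$ thus has measure at most $C\sqrt\delta<\frac14$.

Consequently, in each of $J_\pm$, one of these two intersections is empty for a set of $z$ of positive measure. Let $z$ be a density point of that set. In the first case $E$ has density zero at every point of $Q^+(y)\times\{z\}$. In the second it has density one at every point of $Q^-(y)\times\{z\}$. This is \eqref{eq:close}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:edge}]
We take $\delta$ as in Lemma \ref{lem:close}, and such that $m\delta<1/8$.

\smallskip
\emph{Step 1: calibration.} Let $y\in O$ and $z\in J_+$, and suppose that $Q^+(y)\times\{z\}\subset E^e$. For $y'\in Q^+(y)$ put
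\[
K=\{x_1>y_1',\ x_2>y_2',\ m(x_1+x_2)+x_3>-\tfrac34\},\qquad U=D\times(-1,z).
\]
By \eqref{h1}, the closure of $E\cap K\cap U$ lies in $\{|x_1|<\delta,\ |x_2|<\delta\}$, and hence in $\{x_3>-1\}$. It also misses $\{x_3=z\}$. So Lemma \ref{lem:cut} applies. Every point of $\partial E$ in $Q^+(y')\times(-\frac12,z)$ belongs to $K$. Letting $y'\to y$, we conclude that $E$ is calibrated by $\xi_+$ in $Q^+(y)\times(-\frac12,z)$.

If instead $Q^-(y)\times\{z\}\subset E$, we apply the same argument to $E^e$, the vertex $-\xi_-$ and the normals $-e_1$, $-e_2$, $(-m,-m,1)$. It shows that $E$ is calibrated by $\xi_-$ in $Q^-(y)\times(-\frac12,z)$. For $z\in J_-$ both statements hold on $(z,\frac12)$, with $\xi_+$ and $\xi_-$ exchanged.

\smallskip
\emph{Step 2: structure.} Put $s=\frac12(x_1-x_2)$, $t=\frac12(x_1+x_2)$ and $I=(-\frac14,\frac14)$. Define
\[
g_\pm(s)=\inf\bigl\{t(y)+|s-s(y)|:\ y\in O,\ Q^+(y)\times\{z\}\subset E^e\text{ for some }z\in J_\pm\bigr\},
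\]
with $g_\pm=1$ if there is no such $y$. These functions are $1$-Lipschitz. A point of $O$ above the graph of $g_\pm$ lies in $Q^+(y)$ for some $y$ satisfying the first alternative of \eqref{eq:close} in $J_\pm$. By Lemma \ref{lem:close}, a point of $O$ below this graph lies in $Q^-(y)$ for some $y$ satisfying the second one. Step 1 shows that, within $O\times I$,
\begin{equation}\label{eq:lens}
\begin{aligned}
&E\text{ is calibrated by }\xi_+\text{ in }\{t>g_+\}\cup\{t<g_-\},\\
&E\text{ is calibrated by }\xi_-\text{ in }\{t>g_-\}\cup\{t<g_+\}.
\end{aligned}
\end{equation}
We claim that also, within $O\times I$,
\begin{equation}\label{eq:outside}
\{t>\max(g_+,g_-)\}\subset E^e,\qquad\{t<\min(g_+,g_-)\}\subset E .
\end{equation}
Indeed, let $p$ lie above both graphs. Then $(p,z_-)\in E^e$ for some $z_-\in J_-$, and $E$ is calibrated by $\xi_+$ near $\{p\}\times(-\frac12,\frac14)$. Since $e_3\in-C(\xi_+)$, we get $\{p\}\times I\subset E^e$. The second inclusion follows in the same way from $e_3\in C(\xi_-)$.

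By \eqref{eq:lens}, $E$ is calibrated by $\xi_+$ over the open set of $s$ where $g_+<g_-$, and by $\xi_-$ over the open set where $g_+>g_-$. Over $\{g_+=g_-\}$, by \eqref{eq:outside}, the normal of $E$ agrees almost everywhere with that of $\{t<\min(g_+,g_-)\}$. It is therefore a nonnegative combination of $e_1$ and $e_2$. This proves (R2). It also shows that $E$ is calibrated by a vertex near every point whose coordinate $s$ lies outside the nowhere dense set $\partial\{g_+=g_-\}$.

\smallskip
\emph{Step 3: straightening.} Define
\[
\psi=\min(t,g_-(s))-\min(t,g_+(s)),\qquad\Theta(x)=x+(\psi(x_1,x_2)-\psi(0))\,e_3 .
\]
Then $\Theta$ is a bi-Lipschitz homeomorphism of $\R^3$. Let $B$ be a ball centered at $0$ with $\Theta(B)\subset O\times I$. Consider a segment in $B$ traveled with velocity $w$, where $|w+\xi|\le\kappa$ and $\kappa$ is small.

Along this segment both functions $t-g_\pm(s)$ are strictly decreasing. Apart from at most two points, its image under $\Theta$ therefore lies first above both graphs, then in one of the two regions $\{g_+<t<g_-\}$ and $\{g_-<t<g_+\}$, and finally below both graphs. Some of these stages may be empty. In the first of the two regions the image has velocity $-\xi_++O(\kappa)\in C(\xi_+)$. In the second it has velocity $-\xi_-+O(\kappa)\in C(\xi_-)$. By \eqref{eq:lens} and \eqref{eq:outside}, $1_E\circ\Theta$ is nondecreasing along the segment, with those two points removed.

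This holds for an open set of directions $w$, so $\Theta^{-1}(E)$ is a Lipschitz subgraph $\{t<h(s,x_3)\}$ near $0$. This proves (R1). Since $\Theta$ preserves $s$, (R3) follows from the end of Step 2.
\end{proof}

\subsection{Nested planar minimizers}
For a single set, the next lemma is a variant of the planar results in \cite{ANP,NP}. We need the exceptional set to be countable for a whole family at once.

\begin{lemma}\label{lem:plane}
Let $W'\subset\R^2$ be a convex polygon with $0$ in its interior. Let $\mathcal C$ be a family of minimizers of the corresponding perimeter in an open square $D'$, totally ordered by inclusion. Then each $\partial U$, $U\in\mathcal C$, is a locally finite union of Lipschitz arcs. Moreover, there is a countable set $\mathcal N$ such that every $U\in\mathcal C$ is calibrated by a vertex of $W'$ near each point of $\partial U\setminus\mathcal N$.
\end{lemma}

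\begin{proof}
Let $U\in\mathcal C$, and let $B\Subset D'$ be a disc such that $\partial U\cap\partial B$ is finite. By \cite[4.2.25]{Fed}, the oriented boundary of $U$ in $B$ is the sum, with additive length, of finitely many simple Lipschitz arcs with endpoints on $\partial B$ and countably many loops. Delete the loops and replace each arc by its chord. The result is the boundary of an integer-valued $BV$ function $f$ which equals $1_U$ outside $B$. By the coarea formula, the energy of $\{f\ge1\}$ in $\ov B$ is at most that of the chords. Minimality now implies that there are no loops and that each arc has the same energy as its chord. By the equality case in Jensen's inequality, the normals of each arc lie in $N(\xi')$ for a single vertex $\xi'$ of $W'$. In particular, $U$ is calibrated by a vertex near any point which lies on only one arc.

The set $\partial U$ contains no Jordan curve. Otherwise $U$ or $U^e$ would have a component compactly contained in $D'$, and removing or filling it would lower the energy. Distinct arcs overlap in a set of zero length, so they meet at most once. Thus $\partial U$ is a locally finite graph in $D'$, without cycles and without endpoints.

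Let $x$ lie on at least two arcs. At least four edges of the graph issue from $x$, and the sectors between them belong alternately to $U$ and to $U^e$. These edges extend inside $\partial U$ to simple paths which leave every compact subset of $D'$ and meet only at $x$. Two sectors of $U$ are never adjacent, so they lie in components $V_1,V_2$ of $U$ with
\[
\ov V_1\cap\ov V_2\cap D'=\{x\}.
\]
Associate to $(U,x)$ a pair of rational points $p_i\in V_i$. Suppose that $(\widetilde U,\tilde x)$ receives the same pair, and say $U\subset\widetilde U$. Then $V_i\subset\widetilde V_i$, which forces $x=\tilde x$. Hence only countably many points $x$ arise in this way.
\end{proof}

\subsection{Singular points near a facet}
We now choose coordinates in which $W\cap\{x_3=1\}=W'\times\{1\}$ is a facet and $0\in\inter W'$. We write $\phi=\phi_{e_3}$ for the support function of $W'$, and $D'=\frac12D$.

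\begin{proposition}\label{prop:facet}
Let $E_k$ be minimizers converging to $\{x_3<0\}$ in a neighborhood of $\Q$, and suppose that $\Sigma(E_k)\to Z$. Then $Z\cap(D'\times\{0\})$ is contained in countably many Lipschitz curves.
\end{proposition}

\begin{proof}
\emph{Step 1: limits of level sets.} For $p\in D$, let $u_k(p)$ be the largest height of a point of $\ov E_k\cap\Q$ over $p$. Let $v_k(p)$ be the smallest height of a point of $\ov{E_k^e}\cap\Q$ over $p$. Then $v_k\le u_k$, and both tend to $0$ uniformly by (F2). Almost every vertical line over $\{v_k<u_k\}$ has an entry point. Hence
\begin{equation}\label{eq:gap}
|\{v_k<u_k\}|\le\int_{\partial^*E_k\cap\Q}\nu_3^-\le P_{e_3}(E_k,\Q)\to0 .
\end{equation}
Put $S_k(t)=\{u_k\ge t\}$ and $T_k(t)=\{v_k\le t\}$. Lemma \ref{lem:shadow} applies, with $\eps\to0$, to the sets $S_k(t)$. Through $-E_k^e$ it also applies to the sets $-T_k(t)$.

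Pass to a subsequence along which the families $\{S_k(t):t\in\R\}$ converge, as subsets of $L^1(D')$, to a family $\mathcal C$. This does not change $Z$. The family $\mathcal C$ is totally ordered by inclusion.

We claim that every $U\in\mathcal C$ minimizes $P_\phi$ in $D'$. By \eqref{eq:sh2}, for all Lipschitz $\chi\ge0$ with compact support in $D'$,
\[
\int_{\partial^*U}\chi\,\phi(\nu_U)\le\int_U\phi(\nabla\chi).
\]
Given $F\subset U$ of finite perimeter with $U\setminus F\Subset D'$, take $\chi=\eta\,(1-1_F*\varrho_r)$. Here $\eta$ is a cut-off function equal to $1$ near $\ov{U\setminus F}$, and $\varrho_r$ is a radial mollifier. Using Jensen's inequality and letting $r\to0$, we obtain
\[
\int_{\partial^*U}\eta\,(1-1_F^*)\,\phi(\nu_U)\le\int_{\partial^*F}\eta\,1_U^*\,\phi(\nu_F),
\]
where $1_F^*$ and $1_U^*$ are the Lebesgue densities. The contributions of $\partial^*U\cap\partial^*F$ cancel, and what remains says that $U$ is inward minimizing. By \eqref{eq:gap}, $D'\setminus U$ is a limit of sets $T_k(t_k)$. So $-(D'\setminus U)$ is inward minimizing as well, which means that $U$ is minimal among larger sets. The claim follows by submodularity.

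A \emph{jump} of $\mathcal C$ is a pair $U'\subsetneq U$ in $\mathcal C$ with no element strictly in between. For different jumps the sets $U\setminus U'$ are disjoint and have positive measure, so there are countably many jumps. Let $\Gamma$ be the union of the set $\mathcal N$ of Lemma \ref{lem:plane} and of $\partial U\cup\partial U'$ over all jumps. It is covered by countably many Lipschitz curves. We assume that $(x,0)\in Z$ with $x\in D'\setminus\Gamma$, and derive a contradiction.

\smallskip
\emph{Step 2: jumps.} Choose $x_k\in\Sigma(E_k)$ converging to $(x,0)$, and let $t_k$ be the height of $x_k$. By \eqref{eq:sh1} we may assume that
\[
S_k(t_k)\to U,\qquad D'\setminus T_k(t_k)\to U'\qquad\text{in }L^1(D').
\]
By \eqref{eq:gap}, $U'$ is also the limit of $\{u_k>t_k\}$. Therefore $U'\subset U$, both belong to $\mathcal C$, and no element of $\mathcal C$ lies strictly between them. By \eqref{eq:sh3}, in $D'$,
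\begin{equation}\label{eq:acc}
\text{the sets }S_k(t_k)\text{ accumulate only in }\ov U,\text{ and the sets }T_k(t_k)\text{ only in }D'\setminus U'.
\end{equation}
In particular $x\in\ov U\setminus U'$.

Suppose that $U\ne U'$. Since $x\notin\Gamma$, some disc $B_{2r}(x)$ lies in $U\setminus U'$. Then $\{u_k>t_k\}$ and $\{v_k<t_k\}$ have vanishing measure in this disc as $k\to\infty$. By \eqref{eq:sh3}, they miss $B_r(x)$ for large $k$. So $E_k=\{x_3<t_k\}$ near $x_k$, and $x_k$ is regular. This is a contradiction, and hence $U=U'$ and $x\in\partial U$.

\smallskip
\emph{Step 3: reduction to a vertex or an edge.} Since $x\notin\mathcal N$, the set $U$ is calibrated by a vertex $\xi'$ of $W'$ in some disc $B_{2r}(x)\subset D'$. The point $(\xi',1)$ is a vertex of $W$. Its cone $C$ lies in $\{x_3\le0\}$ and meets $\{x_3=0\}$ in the cone $C'$ of $W'$ at $\xi'$.

Suppose that $\ov U\cap(x-C')$ misses $\partial B_r(x)$. The points of $\ov E_k\cap(x_k-C)\cap\Q$ project into $S_k(t_k)$, and their heights tend to $0$. By \eqref{eq:acc}, for large $k$ none of them lies on the boundary of $B_r(x)\times(-\frac12,\frac12)$. By compactness this remains true for a small translate of $x_k-C$ which contains $x_k$ in its interior. Lemma \ref{lem:cut} then shows that $x_k$ is regular. The same conclusion follows, using $E_k^e$, if $(x+C')\setminus U$ misses $\partial B_r(x)$.

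We are left with vectors $b,b'\in C'$ of length $r$ such that $x-b\in\ov U$ and $x+b'\notin U$. As $U$ is calibrated, $b+b'$ cannot be interior to $C'$. Hence $b=b'$, and this vector is parallel to an edge of $W'$ at $\xi'$. Moreover, the segment $[x-b,x+b]$ lies in $\partial U$. So near $x$ the set $U$ is a half-plane, with the same outer normal as that edge.

Take coordinates $(\tilde x_1,\tilde x_2,\tilde x_3)$ adapted to the corresponding edge of $W$, with $\tilde x_2=x_3$. On the plane $\{x_3=0\}$, the functional $\tilde x_1$ is given by a positive multiple of the outer normal of that edge of $W'$. Center the coordinates at $x_k$, and dilate them by a fixed factor so large that $U$ is a half-plane near the projection of the new cube $\Q$. By \eqref{eq:acc}, in this cube:
\begin{itemize}
\item the sets $\ov E_k\cap\{\tilde x_2\ge0\}$ accumulate only in $\{\tilde x_2=0,\ \tilde x_1\le0\}$;
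\item the sets $\ov{E_k^e}\cap\{\tilde x_2\le0\}$ accumulate only in $\{\tilde x_2=0,\ \tilde x_1\ge0\}$.
\end{itemize}
In addition $P_\xi(E_k,\Q)\to0$, since the limit half-space is calibrated by the midpoint $\xi$ of the edge. Thus \eqref{h1}--\eqref{h3} hold with $\rho=\delta/3$ for large $k$. By Proposition \ref{prop:edge}, $x_k$ is regular, which is the desired contradiction.
\end{proof}

\section{Proof of the main results}
We first describe where singular points can accumulate when the excess vanishes in the limit.

\begin{proposition}\label{prop:limit}
Let $E_k$ be minimizers in open sets exhausting $\R^3$. Suppose that $E_k\to F$ and $\Sigma(E_k)\to Z$, and that $F$ is calibrated in $\R^3$ by a vertex $\xi_+$. Then $Z$ is contained in countably many Lipschitz curves.
\end{proposition}

\begin{proof}
By (F2), $Z\subset\partial F$. Let $C=C(\xi_+)$. Then $\ov F+\inter C\subset F$ and $\ov{F^e}-\inter C\subset F^e$. Consequently,
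\begin{equation}\label{eq:diamond}
a\in\ov F,\quad a'\in\ov{F^e},\quad a'-a\in C\qquad\Longrightarrow\qquad(a+C)\cap(a'-C)\subset\partial F .
\end{equation}
Call a plane \emph{exceptional} if it is parallel to a two-dimensional face of $C$ and meets $\partial F$ in a set of positive area. There are countably many such planes. In \eqref{eq:diamond}, the vector $a'-a$ cannot be interior to $C$. If it is interior to a two-dimensional face, then the parallel plane through $a$ is exceptional.

\smallskip
\emph{Step 1: $Z$ lies in the exceptional planes.} Suppose that a point of $Z$, which we take to be $0$, lies on no exceptional plane. By \eqref{eq:diamond}, the sets $\ov F\cap(-C)$ and $\ov{F^e}\cap C$ are unions of segments or rays of $\partial F$, issuing from $0$ along extreme rays of $-C$ and of $C$ respectively.

Assume that the first set is contained in a ball $B_R$. For a small $y\in\inter C$, the compact set $(y-C)\cap\partial B_R$ lies in $F^e$, and hence in $E_k^e$ for large $k$. By Lemma \ref{lem:cut}, $E_k$ is then calibrated by $\xi_+$ in a fixed neighborhood of $0$. This contradicts $0\in Z$. The same argument applies to the second set, so both are unbounded.

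Thus $\partial F$ contains rays $-\R_+b$ and $\R_+b'$, where $b$ and $b'$ are unit vectors on extreme rays of $C$. If $b\ne b'$, then $b+b'$ is interior either to $C$ or to a face spanned by $b$ and $b'$. Both cases are excluded by \eqref{eq:diamond} with $a=-b$ and $a'=b'$. Hence $b=b'$ is the direction of an edge $[\xi_-,\xi_+]$. In adapted coordinates, $\partial F$ contains the $x_3$-axis.

Near the point $-e_3$ the cone $C$ coincides with $\{x_1\le0,\ x_2\le0\}$. Suppose that a point $a\in\ov F$ with $a_1,a_2\ge0$ lies off the axis. For $a'=-\lambda e_3$ with $\lambda$ large, $a'-a$ is then interior to $C$ or to a face parallel to the axis. This is again excluded. Arguing in the same way for $F^e$, we obtain
\[
\ov F\cap\{x_1\ge0,\ x_2\ge0\}=\ov{F^e}\cap\{x_1\le0,\ x_2\le0\}=\R e_3 .
\]
So $F$ satisfies \eqref{h2}, and by compactness it satisfies \eqref{h1} if $\rho$ is small. On $\partial^*F$ we have $\Phi_\xi(\nu)=\nu_3$, and $1_F$ is monotone in $x_3$. The left-hand side of \eqref{h3} is therefore at most $6\rho\delta$ for $F$.

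Choose $x_k\in\Sigma(E_k)$ with $x_k\to0$. By (F2), the sets $E_k-x_k$ satisfy \eqref{h1}--\eqref{h3} for large $k$. This contradicts Proposition \ref{prop:edge}.

\smallskip
\emph{Step 2: exceptional planes.} Let $\Pi$ be exceptional. Each of the sets $\ov F\cap\Pi$ and $\ov{F^e}\cap\Pi$ is mapped into itself by a two-dimensional cone of translations. Their boundaries relative to $\Pi$ are therefore empty or Lipschitz graphs. Any other point of $\partial F\cap\Pi$ has a neighborhood in $\Pi$ which is contained in $\partial F$. Near such a point $F$ is a half-space, whose outer normal is that of a facet of $W$. After an affine change of variables, Proposition \ref{prop:facet} applies there. Countably many such neighborhoods suffice, and the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Suppose that $\Hh^s(\Sigma(E))>0$ for some $s>1$. At $\Hh^s$-almost every $x\in\Sigma(E)$ there are radii $r_k\to0$ with
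\[
\liminf_{k\to\infty}r_k^{-s}\,\Hh^s_\infty(\Sigma(E)\cap\ov B_{r_k}(x))>0,
\]
see \cite[2.10.19]{Fed}. By Proposition \ref{prop:decay} we may choose such a point $x$ at which the excess tends to zero. Up to a subsequence, $E_k=(E-x)/r_k$ converges to a minimizer $F$, and $\Sigma(E_k)\to Z$. In every ball $B_R$ the set $F$ is calibrated by a vertex. As there are finitely many vertices, one of them calibrates $F$ in $\R^3$.

Since $\Hh^s_\infty$ is upper semicontinuous under convergence of compact sets, $\Hh^s_\infty(Z\cap\ov B_1)>0$. This contradicts Proposition \ref{prop:limit}. Hence $\Sigma(E)$ has dimension at most $1$. By (F1) it is nowhere dense in $\partial E$, so the last assertion follows from (R3).
\end{proof}

In the next two proofs, $\K\subset[0,1]$ is a Cantor set of positive measure, and $I_j=(a_j,b_j)$ are the bounded components of its complement. Every neighborhood of a point of $\K$ contains infinitely many of the $I_j$. Thus, given a separable metric space $Y$, one can choose $y_j\in Y$ so that the points $(a_j,y_j)$ accumulate at every point of $\K\times Y$.

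\begin{proof}[Proof of Theorem \ref{theo:graph}]
(i) Near a regular point take the edge given by (R2). Let $\xi$ be its midpoint and $d=\frac12(\xi_+-\xi_-)$. By assumption $\pm d\in\inter W$. For unit vectors $\nu\in N(\xi_\pm)$ this gives
\[
\xi\cdot\nu=\Phi(\nu)\mp d\cdot\nu\ges1 .
\]
Hence $D_w1_E\ge0$ for all $w$ close to $-\xi$, and $E$ is locally a Lipschitz subgraph.

(ii) Use coordinates adapted to a long edge, and $s,t$ as in the proof of Proposition \ref{prop:edge}. Since $e_3=\frac12(\xi_+-\xi_-)$ lies on $\partial W$, there is $\nu_*$ with $\nu_*\cdot e_3=\Phi(\nu_*)>0$. Both $\xi_+$ and $-\xi_-$ belong to $W$, so necessarily $\pm\nu_*\in N(\xi_\pm)$.

Let $g=\frac12\dist(\cdot,\K)$ on $\bigcup_jI_j$, and $g=0$ elsewhere. Choose $(\sigma_j,c_j)\in Y=\{\pm1\}\times\R$ as explained above, and set
\[
E=\{t<-g(s)\}\cup\bigcup_j\bigl\{s\in I_j,\ t<g(s),\ \sigma_j(\nu_*\cdot x-c_j)<0\bigr\}.
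\]
The boundary of $E$ consists of two kinds of pieces. On the graphs $t=\pm g(s)$ the normal is a positive combination of $e_1$ and $e_2$. In addition, for each $j$ there is a planar wall with normal parallel to $\sigma_j\nu_*$ and area $\les|I_j|^2$. In particular $E$ has locally finite perimeter.

Let $\sigma(s)=\sigma_j$ on $I_j$ and $\sigma=0$ elsewhere, and put $X=\xi+\sigma(s)e_3$. Then $X\in W$ everywhere, and $X\cdot\nu_E=\Phi(\nu_E)$ almost everywhere on $\partial^*E$. The function $\sigma(s)$ is constant on lines of direction $e_3$. By slicing, the flux $\int_{\partial^*F\cap U}X\cdot\nu_F$ is therefore the same for all $F$ with $E\Delta F\Subset U$. Hence $E$ is a minimizer.

Walls with both normals $\pm\nu_*$ accumulate at every point of $\{s\in\K,\ t=0\}$. So $\partial E$ is not a Lipschitz graph near any point of this set, which has positive area.
\end{proof}

For $W=[-1,1]^n$ we have $P_\Phi(E,\cdot)=\sum_i|D_i1_E|$. Suppose that, in a convex open set, $1_E$ is monotone on almost every line parallel to a coordinate axis. The sense of monotonicity may depend on the line. By slicing, $E$ then minimizes each term of the sum separately, so it is a minimizer.

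\begin{proof}[Proof of Theorem \ref{theo:four}]
Take $|\K|>1-\eps/2$, and choose $(p_j,q_j)\in Y=\R^2$ as explained above. Let $\delta_j>0$ have a small sum, and define
\[
Z_j=\{x_3\ge b_j\}\cup\{x_3\in I_j,\ (x_1-p_j)(x_2-q_j)>0\},\qquad u=\sum_j\delta_j1_{Z_j},
\]
\[
E=\{x\in\R^n:x_n<u(x_1,x_2,x_3)\}.
\]
The function $u$ is nondecreasing in $x_3$. For fixed $x_3$, at most one term of the sum depends on $(x_1,x_2)$. That term is monotone in each of these two variables when the other is fixed. Hence $1_E$ is monotone on every coordinate line, and $E$ is a minimizer. If $n\ge5$ and $F$ gives equality in \eqref{def:Qcube}, then equality holds for each term of the energy. Thus $D_41_F=0$, and therefore $F=E$ almost everywhere.

Let $f(x_3)=\sum_{b_j\le x_3}\delta_j$. In the open set $\{x_3\in I_j,\ f(x_3)<x_n<f(x_3)+\delta_j\}$, the boundary of $E$ is the union of the hyperplanes $\{x_1=p_j\}$ and $\{x_2=q_j\}$. By invariance of domain, it is not a topological manifold along their intersection.

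The set of non-manifold points is closed. By the choice of $(p_j,q_j)$, it contains every point with $x_3\in\K$ and $x_n=f(x_3)$, provided $f$ is continuous at $x_3$. Its measure in $(0,1)^{n-1}\times\R$ is thus at least $|\K|$. The total measure of $\partial E$ in this cylinder is at most $1+C\sum_j\delta_j$. The theorem follows if $\sum_j\delta_j$ is small enough.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:almost}]
Fix a compact nowhere dense set $L\subset\R^2$ of positive area. Choose pairwise disjoint discs $B_{4\rho_j}(c_j)$, contained in a bounded set and disjoint from $L$, whose centers accumulate at every point of $L$. Put
\[
Z_j=c_j+\bigl((0,\rho_j)^2\cup(-\rho_j,0)^2\bigr),\qquad E=\Bigl\{x_3<\sum_j\delta_j1_{Z_j}(x_1,x_2)\Bigr\},
\]
where $0<\delta_j<\rho_j$ and $8\rho_j\delta_j\le2^{-j}\omega(\rho_j/4)(\rho_j/4)^2$ for $j\ge1$. The boundary of $E$ is not a manifold along the segments $\{c_j\}\times(0,\delta_j)$, and these accumulate on $L\times\{0\}$.

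Consider a ball $B_r(x)$. Suppose first that its projection meets some $\ov Z_j$ with $r<\rho_j/4$. Then it meets no other $\ov Z_i$, and inside the ball $1_E$ is monotone on almost every coordinate line. So $E$ is a minimizer there.

Otherwise, the vertical walls of $E$ which meet the ball have total area at most
\[
\sum_{\rho_j\le4r}8\rho_j\delta_j\le\omega(r)r^2 .
\]
The rest of the energy of $E$ is $|D_31_E|(B_r(x))$. This is at most $P_\Phi(F,B_r(x))$ for every competitor $F$, because $1_E$ is monotone in $x_3$.
\end{proof}

\end{document}
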